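# ♣ is consistent with all Aronszajn trees being special

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a model of ZFC in which Ostaszewski's principle ♣ holds and every Aronszajn tree is special. Thus ♣ does not imply the existence of a Suslin tree, which answers a question of Juhász.

## 1. Introduction

The principle ♣ [15] asserts that there are cofinal sets $A_\delta\subseteq\delta$ of order type $\omega$, for limit $\delta<\omega_1$, such that every uncountable subset of $\omega_1$ contains some $A_\delta$. Together with CH it is equivalent to ◇ (Devlin), and ◇ yields a Suslin tree (Jensen). Juhász asked whether ♣ alone yields one [14].

A negative answer was claimed in [5], but that argument is known to be flawed, and later work treats the question as open [10, 12, 16]. The best previous results are these.

- ♣ yields a Suslin tree if $\mathrm{cov}(\mathcal M)>\aleph_1$ (Miyamoto) or if $\mathrm{cof}(\mathcal M)=\aleph_1$ (Brendle); see [2]. The stronger principle superclub always yields one (Primavesi [16]).
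- Many countable support iterations that force ♣ preserve Suslin trees (Mildenberger–Shelah [12]).
- Aronszajn trees can be specialized while preserving certain weak diamonds [11], and by $\omega^\omega$-bounding creature forcings [10, 13]. These constructions were not shown to give ♣.

**Theorem.** *Assume CH and $2^{\aleph_1}=\aleph_2$. There is a cardinal-preserving forcing extension in which ♣ holds, every Aronszajn tree is special, $\mathfrak d=\aleph_1$ and $2^{\aleph_0}=\aleph_2$.*

The starting idea is that of Džamonja and Shelah [4]; see also [6]. One iterates with a σ-closed part and a ccc part. Given a countable model $N$, one takes a condition forcing an ordinal outside $N$ into the set to be guessed. One then copies this condition into $N$ infinitely often and finds a common extension of the copies.

Miyamoto's theorem requires us to avoid Cohen reals. We therefore replace the finite changes allowed in [4] by absolutely continuous changes of a measure. Precedents for using measure are Brendle's model of ♣ with large $\mathrm{cov}(\mathcal N)$ [2], and the work of Laver [8] and Hirschorn [7] on trees in random extensions. Building a ccc specializing algebra from countable approximations goes back to Jensen [3]. The main new steps are the Mixing Lemma and the Copying Lemma.

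Besides standard forcing and measure theory, we use two facts.

**Fact A** ([1], with $\omega_1\to(\omega_1,\omega)^2$). In an Aronszajn tree, every uncountable family of pairwise disjoint finite sets has an infinite subfamily in which nodes from different sets are incomparable. The poset of finite specializing functions is ccc.

**Fact B** (Mazur–Orlicz [9]). Let $\Psi$ be sublinear on a real vector space. Suppose vectors $v_t$ and reals $a_t$ satisfy $\sum c_ta_t\le\Psi(\sum c_tv_t)$ for all finitely supported $c\ge0$. Then some linear $\Theta\le\Psi$ satisfies $\Theta(v_t)\ge a_t$ for all $t$.

Stronger conditions are smaller. Measures are finite Borel measures, with the total variation norm. Borel objects are identified with their codes.

## 2. Random colourings

A *node* is a pair $s=(\xi,n)\in\omega_1\times\omega$, and its *level* is $|s|=\xi$. In all our tree orders, $s$ has height $|s|$.

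For $h:\omega_2\to\omega_1$ with countable support, let $\Omega_h$ be the Polish space of arrays of *colours* $x_\alpha(s)\in\omega$, where $|s|<h(\alpha)$. Write $x|\alpha$ for the restriction to coordinates below $\alpha$, and $x_\alpha|\xi$ for the restriction of $x_\alpha$ to levels below $\xi$. We use the same notation for marginals.

The *fibre* $\lambda^w$ of a measure $\lambda$ at $\alpha$ is its conditional law given $x|\alpha=w$. We also use this notation when $w$ contains extra variables, which are ignored. Functions on smaller spaces are regarded as functions on larger ones.

For this section fix $h$, $\alpha$, and a Borel assignment to $w=x|\alpha$ of a tree order $\le_w$ on the nodes of level below $h(\alpha)$. All measures concentrate on points where $x_\alpha$ is injective on chains.

A *field at $\alpha$* is a Borel function $f(s,k;x)$ of a node, a colour and $x|(\alpha+1)$, whose *chain sums*
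$$f[u,k]=\sum_{s\le_wu}|f(s,k;x)|$$
are uniformly bounded. Let $\mathcal G_\xi$ be the σ-algebra generated by $x|\alpha$ and $x_\alpha|\xi$. Put
$$\|f\|_{\lambda,\xi}=\int\sup_{u,k}E_\lambda\big(f[u,k]\mid\mathcal G_\xi\big)\,d\lambda .$$
Equivalently, this is the supremum of $\int f[u,k]\,d\lambda$ over $\mathcal G_\xi$-measurable choices of $u,k$. It is a seminorm in $f$ and is increasing in $\xi$. In $\lambda$ it is increasing, sublinear, and Lipschitz with constant the bound on the chain sums. It is the integral of the norms on the fibres.

Let $\chi(s,k;x)=1[x_\alpha(s)=k]$. Its chain sums are at most $1$ almost everywhere. Write $\chi_{\xi,\zeta}$ for its restriction to levels in $[\xi,\zeta)$, and $\chi_\xi$ for its restriction to levels $\ge\xi$.

A field is *$\xi$-simple* if it is a finite sum of terms
$$1[k=k_j]\cdot1[s\in B_j(w)]\cdot1_{Z_j}(x).$$
Here $Z_j$ is a Borel set depending on $x|(\alpha+1)$, and $B_j(w)$ is an antichain depending Borel-measurably on $w$. All members of $B_j(w)$ must be $\ge_w$ a fixed node $t_j$ of level $\xi$, the *root* of the term. Define
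$$d_\lambda(\xi,\zeta)=\inf\{\|\chi_{\xi,\zeta}-\varphi\|_{\lambda,\xi}:\varphi\text{ is }\xi\text{-simple}\}.$$

**Lemma 1.**

(a) If $\xi\le\zeta\le\zeta'$, then $d_\lambda(\xi,\zeta')\le d_\lambda(\xi,\zeta)+d_\lambda(\zeta,\zeta')$.

(b) The property $d_\lambda(\xi,\zeta)=0$ passes to absolutely continuous measures and to convergent countable sums.

(c) Suppose $d_\lambda(\xi,\zeta)=0$. For almost every $w$, every $\sigma\ll\lambda^w$ and every $\varepsilon>0$, there is a finite set $J$ of pairs $(t,k)$ with $|t|=\xi$ such that the following holds. Deleting from $\chi_{\xi,\zeta}$ all entries $(s,k)$ with $s\ge_wt$ and $(t,k)\in J$ leaves a field of norm $\|\cdot\|_{\sigma,\xi}<\varepsilon$.

*Proof.* (a) Take a $\zeta$-simple field. Outside a set of $w$ of arbitrarily small measure, the level-$\xi$ predecessors of its roots lie in a fixed finite set. Splitting the terms according to these predecessors approximates the field by one that is both $\xi$-simple and $\zeta$-simple. Now use the triangle inequality.

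(b) Work with marginals on the coordinates $\le\alpha$. If $\lambda'=g\lambda$, then
$$\|\chi_{\xi,\zeta}-1[g\le L]\varphi\|_{\lambda',\xi}\le L\|\chi_{\xi,\zeta}-\varphi\|_{\lambda,\xi}+\lambda'(g>L).$$
If $\lambda=\sum\lambda_n$, partition the space into Borel sets on which $\lambda\ll\lambda_n$, and patch together approximations on finitely many of them.

(c) Let $J$ increase through an exhausting sequence. The norms for $\lambda$ decrease to $0$, hence so do the norms on almost every fibre. Since chain sums are at most $1$, this passes to $\sigma\ll\lambda^w$. ∎

## 3. The forcing

By recursion on $\beta\le\omega_2$ we define a preorder $\mathbb S_\beta$ and an $\mathbb S_\beta$-name $\mathbb B_\beta$ for a Boolean algebra. The **induction hypothesis** is that $\mathbb B_\alpha$ is forced to be ccc for each $\alpha<\beta$. For each such $\alpha$ we have chosen an $\mathbb S_\alpha*\mathbb B_\alpha$-name $T_\alpha$ for an Aronszajn tree on $\omega_1\times\omega$. The induction is completed in Corollary 8.

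A *precondition* is a triple $p=(\ell_p,h_p,\mu_p)$ with the following properties.

- $\ell_p$ assigns a cofinal set of order type $\omega$ to each limit ordinal below some countable ordinal.
- $h_p$ has countable support contained in $\beta$, and $\mu_p$ is a probability on $\Omega_p=\Omega_{h_p}$.
- For each $\alpha$ in the support, the restriction $p|\alpha$ (which keeps $\ell_p$) belongs to $\mathbb S_\alpha$. It forces that $T_\alpha$ below level $h_p(\alpha)$ is given by a Borel function $w\mapsto{\le_w}$ of the generic point of $\Omega_{p|\alpha}$. Almost surely $x_\alpha$ is injective on the chains of this order.

These Borel functions are unique up to null sets. Write $x|p$ and $\lambda|p$ for restriction to $\Omega_p$. Put $q\le p$ if (O1) holds and (O2)–(O4) hold at every $\alpha$.

**(O1)** $\ell_q\supseteq\ell_p$, $h_q\ge h_p$, and $\mu_q|p\sim\mu_p$.

**(O2)** $\mu_q^w|p\sim\mu_p^w$ for almost every $w\in\Omega_{q|\alpha}$.

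**(O3)** $d_{\mu_q}(h_p(\alpha),h_q(\alpha))=0$.

**(O4)** For each $\varepsilon>0$ there is a Borel kernel which, for almost every value of $(x|\alpha,\ x_\alpha|h_p(\alpha))$, gives a law for $x_\alpha$ with two properties. It is absolutely continuous with respect to the conditional law under $\mu_q$, and it gives every $\chi_{h_p(\alpha)}[u,k]$ expectation at most $\varepsilon$.

We will use the following observation. Suppose $r\le p$, and $\lambda$ is a measure on a larger space with $\lambda|r\ll\mu_r$. Then
$$\lambda^w|r\ll\mu_r^w\ \text{ a.e.}\quad\Longrightarrow\quad d_\lambda(h_p(\alpha),h_r(\alpha))=0.\tag{1}$$
Indeed, Lemma 1(b) reduces this to the case $\lambda^w|r=\mu_r^w$. In that case the norms of fields on $\Omega_r$ can be computed from $\lambda|r$.

The order is transitive. For (O3) use (1) and Lemma 1(a), and for (O4) compose kernels. Let $\mathbb S_\beta$ consist of the preconditions below the trivial one.

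For a generic $G\subseteq\mathbb S_\beta$ and $\alpha\le\beta$, let $\mathbb B_\alpha$ be the direct limit of the measure algebras of $\mu_{p|\alpha}$, $p\in G$. Each of these is a complete subalgebra of $\mathbb B_\alpha$. So a generic for $\mathbb B_\alpha$ is an array whose restriction to each $\Omega_{p|\alpha}$ is random.

### Extending measures

Let $q\le p$ and $\rho\ll\mu_p$. An *extension* of $\rho$ to $q$ is a measure $\lambda\ll\mu_q$ with $\lambda|p=\rho$. The letter $F$ always denotes a finite subset of $\beta$ containing $0$. (The case $\beta=0$ is trivial.)

An extension is *$F$-causal* if $\lambda^w|p=\rho^w$ almost everywhere, at each $\alpha\in F$. Equivalently, when $x$ is drawn given $x|p$, the law of $x|\alpha$ depends only on the coordinates of $x|p$ below $\alpha$. Put
$$\mathrm{leak}_F(\lambda/p)=\sum_{\alpha\in F}\int\|\lambda^w|p-\rho^w\|\,d\lambda,\qquad
\mathrm{cost}_F(\lambda/p)=\sum_{\alpha\in F}\|\chi_{h_p(\alpha)}\|_{\lambda,h_p(\alpha)} .$$
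Write $\mathrm{cost}_\alpha$ for a single summand. Causal extensions preserve the norms of fields on the smaller space, so costs are subadditive when causal extensions are composed.

The extension is *$(F,\varepsilon)$-thin* if it is $F$-causal and, at each $\alpha\in F$, almost surely $E_\lambda(\chi_{h_p(\alpha)}[u,k]\mid\mathcal G_{h_p(\alpha)})\le\varepsilon$ for all $u,k$.

**Lemma 2.** Let $q\le p$ and $\varepsilon>0$.

(a) There is a single kernel that gives every $\rho\ll\mu_p$ an $(F,\varepsilon)$-thin extension. The extension is equivalent to $\mu_q$ if $\rho\sim\mu_p$.

(b) There is $\eta(|F|,\varepsilon)>0$ such that the following holds. If $\lambda$ extends a probability $\rho\sim\mu_p$ and $\mathrm{leak}_F+\mathrm{cost}_F<\eta(|F|,\varepsilon)$, then $\lambda$ is within $\varepsilon$ of an $(F,\varepsilon)$-thin extension of $\rho$ equivalent to $\mu_q$.

*Proof.* The set $F$ divides $\beta$ into blocks $[\alpha,\alpha')$. We draw the new variables block by block, using only the lower variables $w$ and the old variables of the current block. This ensures causality.

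(a) With probability $1-\varepsilon/2$, draw $x_\alpha$ by the kernel of (O4) for $\varepsilon/2$, and the rest of the block by its conditional law under $\mu_q$. Otherwise draw all new variables of the block by their conditional law under $\mu_q$. Absolute continuity and equivalence follow from (O2) at $\alpha$ and $\alpha+1$.

(b) Start with the conditional law under $\lambda$ of the new variables of the block, using that of $\mu_q$ where it is undefined. Apply it to the old variables distributed according to $\rho^w$. This changes $(\lambda|\alpha')^w$ on average by at most the leak.

On the values of $(w,x_\alpha|h_p(\alpha))$ where the bound $\varepsilon/2$ fails, substitute a kernel from (a). By Markov's inequality their measure is $O(\eta/\varepsilon)$. Finally mix in a very small multiple of the conditional law under $\mu_q$. The total change is at most the sum of the average changes in the blocks. ∎

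We call the kernels from (a), and their individual block kernels, *standard*. Their cost can be made arbitrarily small.

### Limits

Let $(p_n)$ be descending and $h=\sup h_{p_n}$. A *tower* over $(p_n)$ is a sequence of probabilities $\nu_n\sim\mu_{p_n}$ in which $\nu_{n+1}$ is an $(F_n,\varepsilon_n)$-thin extension of $\nu_n$. We require that the $F_n$ increase and cover the support of $h$, and that $\sum\varepsilon_n<\infty$. Towers exist by Lemma 2.

A probability $\lambda$ on $\Omega_h$ is *admissible* if, for all $n$ and at all $\alpha$,
$$\lambda|p_n\ll\mu_{p_n},\qquad\lambda^w|p_n\ll\mu_{p_n}^w\ \text{ a.e.},\qquad d_\lambda(h_{p_n}(\alpha),h(\alpha))=0 .$$

**Lemma 3.** Let $\ell$ be any countable ladder sequence extending all $\ell_{p_n}$.

(a) If $\nu$ is the projective limit of a tower, then $(\ell,h,\nu)$ is a lower bound of $(p_n)$.

(b) If $\lambda$ is admissible, there is a lower bound $(\ell,h,\mu)$ with $\lambda\ll\mu$.

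*Proof.* It suffices to check (O1)–(O4) at the coordinates in the support of $h$. Induction on $\alpha$ then shows that the restrictions are conditions and determine the required parts of the trees.

Fix a tower and such an $\alpha$. For large $n$, the fibres $\nu_n^w$ extend one another, provided the restrictions of $w$ avoid certain null sets. Let $\pi_\alpha^w$ be their limit. If $\tau$ is a measure on the coordinates below $\alpha$ whose marginals are absolutely continuous with respect to the $\mu_{p_n|\alpha}$, we can form $\tau*\pi_\alpha=\int\pi_\alpha^w\,d\tau$.

This measure satisfies (O2) at $\alpha$ over every $p_n$. For large $m$, the conditional expectations of $\chi_{h_{p_m}(\alpha)}[u,k]$ given $\mathcal G_{h_{p_m}(\alpha)}$ are at most $\sum_{j\ge m}\varepsilon_j$. With (1) and Lemma 1(a), this gives (O3). It also gives (O4): use a kernel for $p_m\le p_n$, followed by the conditional law under $\pi_\alpha^w$. Since $\nu=(\nu|\alpha)*\pi_\alpha$, part (a) follows.

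For (b), let $\mu$ be a convex combination, with positive weights, of $\lambda$ and all the measures $\lambda_\alpha=(\lambda|\alpha)*\pi_\alpha$. One of these is $\nu$, so (O1) holds. Fix $\gamma$ in the support.

For $\alpha\le\gamma$, the measure $\lambda_\alpha$ has the form $\tau*\pi_\gamma$, because on $\Omega_{p_n}$, for large $n$, it is $\nu_n$ times a density depending on $x|\alpha$. Each remaining summand agrees with $\lambda$ on coordinates $\le\gamma$, and its fibres at $\gamma$, restricted to $p_n$, are absolutely continuous with respect to $\mu_{p_n}^w$. Its marginal below $\gamma$ equals that of $\lambda_\gamma$.

Hence $\mu^w\gg\pi_\gamma^w$ and $\mu^w|p_n\sim\mu_{p_n}^w$ almost everywhere. This gives (O2) and (O4). Lemma 1(b) gives (O3). ∎

**Lemma 4.**

(a) $\mathbb S_\beta$ is σ-closed. For $\alpha<\beta$, $\mathbb S_\alpha$ is a complete suborder with σ-closed quotient.

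(b) For $\alpha<\beta$ and $\xi<\omega_1$, the conditions with $h_p(\alpha)\ge\xi$ are dense.

(c) $\mathbb S_\beta$ is $\aleph_2$-cc, and has size $\aleph_1$ if $\beta<\omega_2$.

*Proof.* (a) Lemma 3 gives σ-closure. Restriction preserves the order, and $p\le p|\alpha$.

For $r\le p|\alpha$ in $\mathbb S_\alpha$, define $r\wedge p$ by drawing $w$ from $\mu_r$ and the remaining coordinates from $\mu_p^w$. Below $\alpha$ this agrees with $r$, and its fibres from $\alpha$ on are those of $p$. Checking (O1)–(O4) separately below $\alpha$ and from $\alpha$ on gives $r\wedge p\le r,p$. It also gives $r\wedge p'\le r\wedge p$ whenever $p'\le p$ and $r\le p'|\alpha$.

If $(p_n)$ descends in the quotient, choose $r$ in the $\mathbb S_\alpha$-generic below every $p_n|\alpha$. The lower bound of $(r\wedge p_n)$ from Lemma 3(a), with $\ell=\ell_r$, restricts to a condition equivalent to $r$. So it lies in the quotient.

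(b) Since $\mathbb S_\alpha$ is σ-closed and $\mathbb B_\alpha$ is ccc, we may assume that $p|\alpha$ determines $T_\alpha$ below $\xi$ as a Borel function. Enumerate the new nodes as $t_j$. Apply Lemma 1(c) to $p$ over the trivial condition. It shows that the probability that colour $k$ occurs on an old node below $t_j$ tends to $0$ as $k\to\infty$. By Fatou's lemma, almost surely infinitely many colours are unused there.

For $m\ge1$, choose disjoint sets $I_j$ of $j+m$ colours unused below $t_j$, as Borel functions of $x|\alpha$ and the old part of $x_\alpha$. Colour each $t_j$ independently and uniformly from $I_j$, obtaining a measure $\lambda_m$.

Each colour is available to at most one new node. So $\lambda_m$ witnesses (O4) for $1/m$. Also, by dominated convergence, the new part of $\chi$ is approximated in norm by its restrictions to finitely many pairs $(s,k)$. These are limits of simple fields as in Lemma 1(a), so (O3) holds. The measure $\sum2^{-m}\lambda_m$ gives the required extension of $p$.

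(c) The size follows from CH. Given $p_\gamma\in\mathbb S_{\omega_2}$ for $\gamma<\omega_2$, Fodor's lemma gives $\gamma<\gamma'$ with $p_\gamma\in\mathbb S_{\gamma'}$ and $p_{\gamma'}|\gamma'=p_\gamma|\gamma$. Then $p_\gamma\wedge p_{\gamma'}$ extends both. ∎

Let $G\subseteq\mathbb S_\beta$ be generic and $W=V[G]$. We record four consequences.

1. Every countable subset of $G$ has a lower bound in $G$.
2. For $\alpha<\beta$, the algebra $\mathbb B_\alpha$ is still ccc in $W$ and still forces that $T_\alpha$ is Aronszajn. Indeed, $\mathbb B_\alpha$ followed by finite specialization of $T_\alpha$ is ccc, and σ-closed forcing preserves the ccc of ground model posets.
3. Hence, for $\alpha<\beta$, every $\mathbb B_\alpha$-name for a real is a Borel function of the generic point of $\Omega_{p|\alpha}$ for some $p\in G$. We say that $p$ *reads* the name.
4. For $\alpha<\alpha'\le\beta$, $\mathbb B_\alpha$ is a complete subalgebra of $\mathbb B_{\alpha'}$. The projection of $C$ is $\{w:\mu_p^w(C)>0\}$, independently of $p$ by (O2). By item 3, the quotient by a generic $w$ is the direct limit of the measure algebras of $\mu^w_{p|\alpha'}$, computed in $W[w]$.

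## 4. The Mixing Lemma

Work in $W$. Fix $p\in G$, a probability $\rho\sim\mu_p$, a set $F$, and $\eta>0$. A *candidate* for $(p,\rho,F,\eta)$ is a quadruple $i=(r_i,r_i^*,\kappa_i,S_i)$ such that:

- $r_i^*\le r_i\le p$ belong to $G$, and $\kappa_i$ extends $\rho$ to $r_i^*$;
- $\kappa_i|r_i$ is $F$-causal over $p$, with $\mathrm{cost}_F<\eta$;
- $S_i$ assigns to finitely many $\alpha$ with $h_{r_i}(\alpha)<h_{r_i^*}(\alpha)$ a finite set $S_i^\alpha$ of nodes of level $h_{r_i}(\alpha)$. For other $\alpha$, $S_i^\alpha=\emptyset$.

No bound on cost or leak is imposed between $r_i$ and $r_i^*$. A set of candidates is *cofinal* if every member of $G$ is extended by some $r_i$.

**Lemma 5 (Mixing).** Let $I$ be a cofinal set of candidates. There is a finitely supported probability vector $c$ on $I$ with the following property. For every sufficiently strong $q\in G$ there are $F$-causal extensions $\kappa_i^+$ of $\kappa_i$ to $q$, for $i$ in the support of $c$, such that:

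(i) $\sum c_i\,\mathrm{cost}_F(\kappa_i^+/r_i^*)<2\eta$;

(ii) $\lambda=\sum c_i\kappa_i^+$ satisfies $\mathrm{leak}_F(\lambda/p)+\mathrm{cost}_F(\lambda/p)<2\eta$;

(iii) for $\alpha\in F$ and every Borel choice of a node $u$ from $x|\alpha$,
$$\sum c_i\,\kappa_i^+(u\ge t\text{ for some }t\in S_i^\alpha)<2\eta.$$

*Proof.* Write $F=\{\alpha_0<\dots<\alpha_m\}$ and $\alpha_{m+1}=\beta$. In Steps 1–4, fix $l\le m$, put $\alpha=\alpha_l$, and work in $W[w]$ for a $\mathbb B_\alpha$-generic $w$.

Let $Q=\mathbb B_{\alpha_{l+1}}/w$, which is ccc if $l<m$. For $q\in G$, let $L_q$ be the cone of measures absolutely continuous with respect to $\mu^w_{q|\alpha_{l+1}}$. Choose versions of the fibres with $\kappa_i^w\ll\mu_{r_i^*}^w$, and let $\rho_i=\kappa_i^w|\alpha_{l+1}$.

For a finite family $v=(\sigma_j)$ with $\sigma_j\in L_{q_j}$ and $q_j\le q$, put
$$K_q(v)=\sup_{u,k}\sum_j\int\chi_{h_q(\alpha),h_{q_j}(\alpha)}[u,k]\,d\sigma_j,$$
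where $u,k$ are Borel functions of $x_\alpha|h_q(\alpha)$. For a single measure this is its cost at $\alpha$. Call $v$ a *refinement* of $\sigma\in L_q$ if $\sum\sigma_j|q\le\sigma$. The missing mass is its *defect*, $\mathrm{def}(v)$.

**Step 1: small refinements.** *Suppose events $C_{q'}$ in the measure algebra at $q'$ are given for all $q'\le q$ in $G$. Suppose that for every $r\le q$ in $G$, the events with $q'\le r$ are predense in $Q$. Then every probability $\sigma\in L_q$ has refinements, with $\sigma_j$ concentrated on $C_{q_j}$, for which the defect and $K_q$ are arbitrarily small.*

For each $\xi<\omega_1$, extend $\sigma$ at cost less than $\varepsilon$ to some $r_\xi\in G$ with $h_{r_\xi}(\alpha)\ge\xi$. The projections to $r_\xi$ of finitely many $C_{q'}$, $q'\le r_\xi$, cover all but $\varepsilon$ of this measure. Make these projections disjoint, and lift each piece by conditioning on the corresponding $C_{q'}$. This gives a refinement $v_\xi$.

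By Lemma 1(c), there is a finite set $J_\xi$ of nodes of level $h_{r_\xi}(\alpha)$ such that the nodes outside the cones above $J_\xi$ contribute less than $2\varepsilon$ to $K_q(v_\xi)$. By Fact A, choose $n$ pairwise incomparable sets $J_\xi$. A chain meets at most one of them. So the average of the corresponding $v_\xi$ has $K_q\le2\varepsilon+1/n$.

**Step 2: a penalty.** Let $\mathsf m$ be the law of $x_\alpha|h_p(\alpha)$ under $\mu_p^w$. Let $X_1$ be the space of countably supported arrays $a(s,k)\in L^1(\mathsf m)$ for which
$$\|a\|=\int\sup_{u,k}\sum_{s\le u}|a(s,k)|\,d\mathsf m<\infty .$$
For $r\le p$ and $\sigma\ll\mu_r^w$, define $a(\sigma)\in X_1$ as follows. Its entry at $(s,k)$, for $h_p(\alpha)\le|s|<h_r(\alpha)$, is the $\mathsf m$-density of the marginal of $1[x_\alpha(s)=k]\sigma$. Other entries are $0$. Then $\|a(\sigma)\|=K_p(\sigma)$.

Let $X_0$ be the space of signed measures absolutely continuous with respect to $\mu_p^w$. Give $X=X_0\oplus X_1$ the sum norm, and put
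$$\mathbf e_i=\big(\kappa_i^w|p-\rho^w,\ \ a(\kappa_i^w)+1_{S_i^\alpha\times\{0\}}\big),\qquad P_l(c)=\Big\|\sum c_i\mathbf e_i\Big\|.$$
Note that $\|\mathbf e_i\|\le4$.

*Let $\Lambda$ be a functional on $X$ of norm at most $1$. There is $\xi<\omega_1$ such that for every $r\le p$ in $G$ with $h_r(\alpha)\ge\xi$ there are bounded Borel functions $\vartheta_0$ on $\Omega_p$ and $\vartheta_1$ on $\Omega_r$ satisfying*
$$\Lambda(\mathbf e_i)=\int\vartheta_0\,d(\kappa_i^w|p-\rho^w)+\int\vartheta_1\,d\kappa_i^w\quad\text{whenever }r_i\le r,\tag{2}$$
*and $\int\vartheta_1\,d\sigma\le K_p(\sigma)$ for all $\sigma\ll\mu_r^w$.*

To see this, let $\Lambda_t$ be the supremum of $\Lambda$ over arrays supported above $t$ whose chain sums are at most $1$. The sum of the $\Lambda_t$ over any finite antichain is at most $1$. By Fact A, $\Lambda_t=0$ for all $t$ from some level $\xi$ on. By truncation, $\Lambda$ then vanishes on every array supported above such a $t$.

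If $r_i\le r$, Lemma 1(c) for $r_i^*\le r$ shows that $\Lambda$ vanishes on the part of $a(\kappa_i^w)$ at levels $\ge h_r(\alpha)$. It also vanishes on $1_{S_i^\alpha\times\{0\}}$. Now let $\vartheta_0$ and $\vartheta_1$ represent the bounded functionals $\Lambda|X_0$ and $\sigma\mapsto\Lambda(a(\sigma))$.

**Step 3: pulling back through a block.** A *gauge* is a nonnegative sublinear function on the finitely supported vectors $c:I\to[0,\infty)$ that is Lipschitz in the $\ell^1$ norm. A vector $b\in\mathbb R^I$ is *below* a gauge $\Gamma$ if $\sum c_ib_i\le\Gamma(c)$ for all $c$.

Suppose $l<m$ and $\Gamma$ is a $Q$-name for a gauge with Lipschitz constant $C$. Given finitely many $\sigma_i\in L_q$, where $q$ reads $\Gamma$ on these indices, put
$$\Gamma\langle(\sigma_i)\rangle=\int\Gamma_x\Big(\big(\tfrac{d\sigma_i}{d\mu}(x)\big)_i\Big)\,d\mu(x).$$
This does not depend on the dominating measure $\mu$. It is unchanged when all the $\sigma_i$ are extended by the same kernel.

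For a finitely supported family $v=(v_{i,q})$ with $v_{i,q}\in L_q$, define
$$\Psi(v)=\inf\Big\{\Gamma\Big\langle\Big(\sum_q\sigma_{i,q}\Big)_i\Big\rangle+\sum_{i,q}K_q(\sigma_{i,q})\Big\}.$$
The infimum is over extensions $\sigma_{i,q}$ of the $v_{i,q}$ to a common, sufficiently strong member of $G$.

Standard kernels move any two such choices to a common condition at arbitrarily small cost. Hence $\Psi$ is sublinear, and $\Psi(v)\le C\|v\|$. If $v'\le v$, multiplying the extensions by the densities $dv'/dv$ gives $\Psi(v')\le\Psi(v)+C\|v-v'\|$. So $\Psi$ is $C$-Lipschitz. It extends sublinearly to signed families by $\Psi(v)=\inf_{v'\ge0}(\Psi(v')+C\|v-v'\|)$.

Let $\Gamma^\downarrow(c)$ be the value of $\Psi$ on the family with $c_i\rho_i$ in position $(i,r_i^*)$. This is a gauge in $W[w]$.

**Step 4: duality.** *If $b$ is below $P_l+\Gamma^\downarrow$, there are a functional $\Lambda$ on $X$ of norm at most $1$ and a $Q$-name $b'$ for a bounded vector below $\Gamma$ such that*
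$$b_i\le\Lambda(\mathbf e_i)+\int b_i'\,d\sigma+K_{r_i^*}(\sigma)\tag{3}$$
*whenever $\sigma$ extends $\rho_i$ to a condition reading $b_i'$.*

Regard a refinement $v$ of $\rho_i$ as a family supported at the index $i$. Associate with it the vector $(v,\mathbf e_i)$ and the number $b_i-K_{r_i^*}(v)-C\,\mathrm{def}(v)$.

These data satisfy the hypothesis of Fact B for $\Psi\oplus\|\cdot\|$. Indeed, extensions of the members of $v$ add up to an extension of $\rho_i$, apart from the defect. The cost of this sum is at most $K_{r_i^*}(v)$ plus the costs of the individual extensions. We obtain a linear $\Theta\le\Psi$ and a functional $\Lambda$ with
$$b_i\le\Lambda(\mathbf e_i)+\Theta(v)+K_{r_i^*}(v)+C\,\mathrm{def}(v)\tag{4}$$
for every refinement $v$ of $\rho_i$.

In position $(i,q)$, the functional $\Theta$ is integration against a Borel function $b_{i,q}$ with $|b_{i,q}|\le C$. For the $Q$-generic point $x$, let
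$$b_i'=\sup_{r\in G}\ \inf_{q\in G,\,q\le r}b_{i,q}(x).$$
If $c$ is rational and $q$ reads $\Gamma$ on its support, then $\Theta\le\Psi$ gives $\sum c_ib_{i,q}\le\Gamma_x(c)$ almost everywhere. So $b'$ is forced to be below $\Gamma$.

Given $\sigma$ as in (3), apply Step 1 to the events $\{b_{i,q'}<b_i'+\varepsilon\}$. They are predense as required, by the definition of $b_i'$. We get a refinement $v$ with
$$\Theta(v)\le\int b_i'\,d\sigma+(C+1)\varepsilon,\qquad K_{r_i^*}(v)\le K_{r_i^*}(\sigma)+\varepsilon,\qquad\mathrm{def}(v)\le\varepsilon.$$
Substituting in (4) proves (3).

**Step 5: a small value.** Return to $W$. Define names for gauges by
$$\Gamma_m=P_m,\qquad\Gamma_l=P_l+\Gamma_{l+1}^\downarrow.$$
Since $\alpha_0=0$, we have $\Gamma_0\in W$. We claim that $\Gamma_0(c)<2\eta$ for some probability vector $c$.

Otherwise the constant vector $b^0=2\eta$ is below $\Gamma_0$. Apply Step 4 successively to obtain names $\Lambda_l$ and $b^{l+1}$ for $l<m$. Fact B gives a name $\Lambda_m$ with $b_i^m\le\Lambda_m(\mathbf e_i)$.

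By the ccc, a single $r\in G$ works in Step 2 for all the $\Lambda_l$. By cofinality, choose $i$ such that $r_i\le r$ and $r_i$ reads all the resulting functions $\vartheta_0,\vartheta_1$. Let $\kappa^+$ be an $F$-causal extension of $\kappa_i$, of cost less than $\eta$, to a condition reading all the $b_i^l$. Apply (3) to its fibres, integrate, and sum over $l$:
$$2\eta\le\sum_{l\le m}\int\Lambda_l(\mathbf e_i)\,d\kappa^++\mathrm{cost}_F(\kappa^+/r_i^*).$$
By (2), each integral can be computed from $\kappa_i|r_i$. The $\vartheta_0$ term is zero, because $\kappa_i|r_i$ is causal over $p$. The $\vartheta_1$ term is at most $\mathrm{cost}_{\alpha_l}((\kappa_i|r_i)/p)$. The right side is therefore less than $2\eta$, a contradiction.

**Step 6: assembling the measures.** Fix $c$ with $\Gamma_0(c)<2\eta$. For $l=0,\dots,m$ we construct causal extensions $\tau_i$ of $\kappa_i|\alpha_l$ to a common $q|\alpha_l$ such that
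$$\sum_{j<l}\Big(P_j\langle(c_i\tau_i|\alpha_j)\rangle+\sum_ic_i\,\mathrm{cost}_{\alpha_j}(\tau_i/r_i^*)\Big)+\Gamma_l\langle(c_i\tau_i)\rangle<2\eta.\tag{5}$$
The case $l=0$ is the choice of $c$.

Given the $\tau_i$, let $c_i(w)$ be the density of $c_i\tau_i$. In $W[w]$, choose extensions $\sigma_i$ of $\rho_i$ such that the $c_i(w)\sigma_i$ nearly attain $\Gamma_{l+1}^\downarrow(c(w))$. By the ccc and standard kernels, we may assume that they live on one fixed member of $G$.

Choose a stronger member of $G$ reading their names. Extend both the $\tau_i$ and the $\sigma_i$ to it by common standard kernels. Integrating $\sigma_i$ against $\tau_i$ gives (5) for $l+1$.

At $l=m$, complete the measures using the fibres of $\kappa_i$ and a standard kernel on the last block. Call the results $\kappa_i^+$. Standard kernels carry them to any stronger $q$ while preserving (5).

By causality, $(\kappa_i^+)^w|r_i^*=\kappa_i^w$. Hence the $X_0$ parts of the penalties in (5) add up to $\mathrm{leak}_F(\lambda/p)$. The $X_1$ parts bound the sums in (iii). Together with the costs appearing in (5), they also bound $\mathrm{cost}_F(\lambda/p)$. This proves (i)–(iii). ∎

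## 5. Copying into a countable model

Work in $V$. Let $N\prec H(\theta)$ be countable and contain the construction so far, where $\theta$ is large. Put $\delta=N\cap\omega_1$. Let $G_N\subseteq\mathbb S_\beta\cap N$ be a filter generic over $N$. Fix increasing finite sets $F_n$ with union $N\cap\beta$. List as $\dot I_n$ the names in $N$ for sets of quadruples, each name infinitely often.

We build a descending sequence $(p_n)$ generating $G_N$, and a tower $(\nu_n)$ with $\nu_n\in N$. At step $n$ choose positive rationals $\eta_n<\varepsilon_n\le2^{-n}$ such that
$$2\eta_n\le\eta(|F_n|,\varepsilon_n),\qquad|F_j|\,\varepsilon_n<2^{j-n-1}\eta_j\quad(j<n).$$

*Case 1.* Some member of $G_N$ forces that the candidates for $(p_n,\nu_n,F_n,\eta_n)$ in $\dot I_n$ are cofinal. By genericity we find in $N$ a mixture $\sum c_i\kappa_i^+$ as in Lemma 5, on a condition $p_{n+1}\in G_N$ as strong as we like. By Lemma 2(b), choose an $(F_n,\varepsilon_n)$-thin $\nu_{n+1}\sim\mu_{p_{n+1}}$ within $\varepsilon_n$ of this mixture.

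*Case 2.* Otherwise, take a standard $(F_n,\varepsilon_n)$-thin extension of cost less than $\eta_n/2$.

Let $\nu$ be the limit, and let $q$ be the lower bound from Lemma 3(a). By Lemma 4(b), $h_q(\alpha)=\delta$ for $\alpha\in N\cap\beta$. Take a generic $G\ni q$ and put $M=N[G]$. Then $M\prec H(\theta)^W$, $M\cap V=N$ and $G\cap N=G_N$. Fix $q^*\le q$ in $G$.

**Lemma 6.** Let $\kappa$ extend $\nu$ to $q^*$, and let $S$ be a finite assignment of nodes of level $\delta$ as in the definition of a candidate. Suppose $(q,q^*,\kappa,S)\in I\in M$. Then for infinitely many $n$, Case 1 occurs with a mixture of members of $I\cap N$.

*Proof.* Suppose $\dot I_n$ names $I$ and Case 2 occurs. Then $\nu$ is $F_n$-causal over $p_n$ with cost less than $\eta_n$, so $(q,q^*,\kappa,S)$ is a candidate. Since $q$ extends every member of $G\cap M$, elementarity shows that the candidates in $I$ are cofinal. This contradicts Case 2. ∎

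We use two kinds of *tests* on measures $\lambda\ll\mu_{q^*}$. In both, $\alpha\in N\cap\beta$.

- A *plain test* consists of $\alpha$ and a uniformly bounded sequence $(U_a)_{a<\omega}$ of Borel functions on some $\Omega_{p_n}$. Its value is the supremum of $\int U_{a(y|\alpha)}(y)\,d\lambda(y)$ over Borel choices $a$.
- A *field test* consists of $\alpha$, a level $\xi<\delta$, and two fields $\psi,\varphi$ at $\alpha$. Here $\psi\in N$ lives on some $\Omega_{p_n}$ and vanishes below level $\xi$, while $\varphi$ is $\delta$-simple on $\Omega_{q^*}$. Its value is $\|\chi_\xi-\psi-\varphi\|_{\lambda,\xi}$.

**Lemma 7 (Copying).** Let $\lambda\ll\mu_{q^*}$ be a probability and $\varepsilon>0$. Suppose we are given finitely many tests, with simple fields $\vec\varphi$, and finitely many Borel subsets $\vec Z$ of $\Omega_{q^*}$. Suppose $(q,q^*,\vec Z,\vec\varphi)\in\mathcal P\in M$.

Then there are $(r,r^*,\vec Z',\vec\varphi')\in\mathcal P\cap N$, with $r,r^*\in G_N$, and a probability $\lambda'\ll\lambda$ such that:

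(a) $\lambda'(Z\triangle Z')=0$ for each listed set $Z$;

(b) passing from $\lambda$ to $\lambda'$, and replacing $\psi$ by $\psi+\varphi'$ in each field test, increases the value of each test by less than $\varepsilon$.

*Proof.* It suffices to obtain errors $O(\varepsilon)$, with constants depending only on the given tests and the number of sets.

**Step 1: representing the part outside $N$.** Let $F\subseteq N$ contain $\alpha$, and also $\alpha+1$ if it is below $\beta$, for every test. Let $\kappa\sim\mu_{q^*}$ be an $F$-causal extension of $\nu$. Truncating and normalizing, assume $\lambda=g\kappa$ with $0\le g\le L$, where $L\ge1$.

Represent each block kernel of $\kappa$ as a Borel function of its inputs and an independent sequence of fair bits. Thus $\kappa$ is the law of
$$y=\Phi(x,z),\qquad x\sim\nu,\quad z\in(2^\omega)^F\text{ uniform and independent of }x.$$
For $\alpha\in F$, the restriction $y|\alpha$ depends only on $(x|\alpha,z|\alpha)$, and the higher blocks use $z|\alpha$ only through $y|\alpha$.

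For a test, let $\mathcal H$ be the σ-algebra generated by $x|\alpha$, $x_\alpha|\xi$ and $z|\alpha$, taking $\xi=0$ for plain tests. On functions of $y$, conditioning on $\mathcal H$ is the same as conditioning on $\mathcal G_\xi$.

Choose $n_0$ so large that $F\subseteq F_{n_0}$, all the $U_a$ and $\psi$ live on $\Omega_{p_{n_0}}$, each $\xi\le h_{p_{n_0}}(\alpha)$, and $L\sum_{j\ge n_0}\varepsilon_j<\varepsilon$. Require also a function $0\le g_0\le L$ of $x|p_{n_0}$ and finitely many bits of $z$ with $E|g(y)-g_0|<\varepsilon$.

For each field test put
$$e=|\chi_{\xi,h_{p_{n_0}}(\alpha)}-\psi|,\qquad f=|\chi_\delta-\varphi|,\qquad R=\sup_{u,k}E\big(g_0\,(e+f)[u,k]\mid\mathcal H\big).$$
Then $ER$ is at most the value of the test plus $O(\varepsilon)$.

Let $z'$ agree with $z$ on the first $d$ bits of each sequence, and be independent otherwise. Choose $d$ so large that $g_0$ uses only these bits and
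$$E|Y(x,z)-Y(x,z')|<\varepsilon\quad\text{for each }Y=R\text{ and each }Y=L1_Z(y).\tag{6}$$
Put $D=2^{d|F|}$. Given $z'$, the law of $z$ has density at most $D$.

**Step 2: reduction to finitely many random variables.** For each field test, use (O3) to choose a $\delta$-simple $\tilde\varphi$ with $\|\chi_\delta-\tilde\varphi\|_{\kappa,\delta}<\varepsilon/(LD)$. By causality at $\alpha+1$, this says that
$$\int\Delta\,d\nu<\frac{\varepsilon}{LD},\quad\text{where }\ \Delta(x)=\int\sup_{u,k}E\big((\chi_\delta-\tilde\varphi)[u,k]\mid x,z|\alpha\big)\,dz.\tag{7}$$
Put $\tilde f=|\tilde\varphi-\varphi|$. Define $\tilde R$ like $R$, with $\tilde f$ in place of $f$. Then $E|R-\tilde R|<\varepsilon$. Let $S^\alpha$ consist of all roots of the fields $\varphi,\tilde\varphi$ at $\alpha$.

The function $\tilde f[u,k]$ is determined by a finite *pattern*. The pattern records which antichains of the terms of colour $k$ meet the chain below $u$, and which of them meet it at the same node. It depends only on $u$, $k$ and $y|\alpha$.

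For each term, with root $t$ and colour $k$, and each pattern, define a bounded random variable $Y_j$. If some $u\ge t$ realizes the pattern, let $Y_j$ be $e[t,k]$ plus the function determined by the pattern. Otherwise let $Y_j=0$. Then
$$\tilde R=\max\Big(R_0,\ \max_jE(g_0Y_j\mid\mathcal H)\Big),\quad\text{where }\ R_0=\sup_{u,k}E(g_0\,e[u,k]\mid\mathcal H).\tag{8}$$
The variable $R_0$ depends only on $x|p_{n_0}$ and the shared bits.

Let $\mathcal Y$ be the finite list of all the $Y_j$, all the $1_Z$, and $g$. Fix a rational $0<\varepsilon'<\varepsilon/(L|\mathcal Y|)$. Choose $n_1\ge n_0$ and bounded functions $Y^0\in N$ of $(x|p_{n_1},z)$ such that
$$E|Y-Y^0|<\varepsilon'\qquad(Y\in\mathcal Y).\tag{9}$$

**Step 3: reflection.** We may assume that $\varepsilon$ and $L$ are rational. Let $I$ be the set of quadruples $(r,r^*,\kappa',S')$ such that $r^*\le r\le p_{n_1}$ lie in $G$, the probability $\kappa'\ll\mu_{r^*}$ is $F$-causal over $r$, and there are objects with the following properties.

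- $\Phi'$ represents $\kappa'$ over $r$ as in Step 1.
- $(r,r^*,\vec Z',\vec\varphi')\in\mathcal P$.
- $\varphi'$ and $\tilde\varphi'$ are $h_r(\alpha)$-simple, with the same numbers of terms and the same colours as $\varphi$ and $\tilde\varphi$. Their roots form $S'$.
- The analogue of (7) holds. The analogues of (9) hold for the corresponding $Y_j'$ and $1_{Z'}$, with the same functions $Y^0$.

All parameters of this definition lie in $M$, and $(q,q^*,\kappa,S)\in I$. Take a large $n$ from Lemma 6, with mixture $\sum c_i\kappa_i^+$. For each $i$ in its support, choose witnesses in $N$ and define a probability $\mathbb P_i$ by the following experiment.

1. Draw $x'$ from $\kappa_i|r_i$, and independently draw the coupled pair $(z,z')$.
2. Put $y'=\Phi'(x',z')$.
3. Extend $y'$ to $\Omega_{p_{n+1}}$ by the conditional law of $\kappa_i^+$, and then to $x\in\Omega_q$ by the conditional law of $\nu$.
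4. Put $y=\Phi(x,z)$.

The law of $(x|p_{n_1},z,z')$ is the same as in Step 1. The $c$-average of the laws of $x$ is within $\varepsilon_n$ of $\nu$. The law of $y$ is absolutely continuous with respect to $\kappa$, by the density bound $D$.

Let $\mathcal H'$ be generated by $\mathcal H$ and $z'|\alpha$. Every kernel used after $p_{n_0}$ is $F$-causal, which has two consequences. First, for a function of $(x|p_{n_1},z)$, its conditional expectation given $\mathcal H'$ is given by the same formula as its conditional expectation given $\mathcal H$ in Step 1. The same holds with $z'$ in place of $z$. Second, $x$ is conditionally independent of $(z|\alpha,z'|\alpha)$ given $x|\alpha$.

Write $\|\cdot\|_i$ for the field norm computed with $\mathbb P_i$ and $\mathcal H'$. Define $f',\tilde f'$ on $\Omega_{r_i^*}$ from the primed fields, as $f,\tilde f$ were defined. The following estimates hold on average over $i$, where $o(1)$ refers to $n\to\infty$.

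**(E1)** $E_i|Y(y)-Y^0(x,z)|\le\varepsilon'+o(1)$, and $E_i|Y'(y')-Y^0(x,z')|\le\varepsilon'$, provided (9) is chosen with the extra precision described next. The second estimate is the reflected form of (9). For the first, the density bound gives
$$E_i|Y(y)-Y^0(x,z)|\le D\,E_i\int|Y-Y^0|(x,z)\,dz,$$
whose average is at most $D\,E|Y-Y^0|+o(1)$. As $D$ was fixed before Step 2, we may and do choose the $Y^0$ with $E|Y-Y^0|<\varepsilon'/D$.

**(E2)** $\|f-\tilde f\|_i\le D\,E_i\Delta(x)\le\varepsilon/L+o(1)$, by the same density bound and (7). Also $\|f'-\tilde f'\|_i\le\varepsilon/L$, by the reflected form of (7) and causality.

**(E3)** Let $\chi^{\rm gap}$ be the restriction of $\chi$ to the levels in
$$[h_{p_{n_0}}(\alpha),h_{r_i}(\alpha))\cup[h_{r_i^*}(\alpha),\delta).$$
Then $\|\chi^{\rm gap}\|_i\le\sum_{j\ge n_0}\varepsilon_j+3\eta_n$. The part from $p_n$ to $r_i$ costs less than $\eta_n$, since $i$ is a candidate. The part from $r_i^*$ to $p_{n+1}$ is bounded by Lemma 5(i). The other parts use the thin kernels of the tower. These are causal at $\alpha+1$, so their bounds hold for any absolutely continuous input law.

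**(E4)** The probability that a node of $S_i^\alpha$ lies below a node of $S^\alpha$ is at most $2D|S^\alpha|\eta_n$. At the price of the factor $D$, we may take $z$ independent of everything else. Then $y|\alpha$ is obtained from $x|(p_{n+1}|\alpha)$ by a kernel that does not depend on $i$. Fix the randomness of that kernel. For each $t\in S^\alpha$, apply Lemma 5(iii) to the highest node of $\bigcup_iS_i^\alpha$ below $t$.

Multiply all these errors by $L$, and multiply those in (E4) also by a bound for the chain sums of $e+\tilde f'+\tilde f$. For large $n$, the average of the resulting sum is $O(\varepsilon)$. Fix one $i$ for which the sum is $O(\varepsilon)$.

**Step 4: the tests.** Let $\lambda_0$ be the image of $g_0\mathbb P_i$ under $y$. By the first consequence of causality, the value of a plain test at $\lambda_0$ is at most its old value plus $O(\varepsilon)$.

For a field test,
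$$|\chi_\xi-\psi-\varphi'-\varphi|=e+\chi^{\rm gap}+f'+f .$$
By (E2) and (E3), we may replace this field by $e+\tilde f'+\tilde f$. Outside the event in (E4), no chain meets the supports of both $\tilde f'$ and $\tilde f$. So the new value at $\lambda_0$ is at most
$$E_i\max\Big(R_0,\ \max_jE_i(g_0Y_j\mid\mathcal H'),\ \max_jE_i(g_0Y_j'\mid\mathcal H')\Big)+O(\varepsilon).$$
Use (E1) to replace $Y_j$ by $Y_j^0(x,z)$ and $Y_j'$ by $Y_j^0(x,z')$. The resulting expression can be computed in the original space of Step 1. By (8), (9) and (6), it is at most
$$E\max\big(\tilde R(x,z),\tilde R(x,z')\big)+O(\varepsilon)\le ER+O(\varepsilon).$$

Likewise, (6), (9) and (E1) give $\lambda_0(Z\triangle Z')=O(\varepsilon)$ and $E_i|g(y)-g_0|=O(\varepsilon)$. Take the image of $g(y)\mathbb P_i$ under $y$, delete the sets $Z\triangle Z'$, and normalize. The result $\lambda'$ is absolutely continuous with respect to $\lambda$ and within $O(\varepsilon)$ of $\lambda_0$. The Lipschitz constants of the new tests depend only on the given tests, so (b) follows. ∎

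**Corollary 8.** $\mathbb S_\beta$ forces that $\mathbb B_\beta$ is ccc.

*Proof.* Suppose $p$ forces that $(E_\gamma)_{\gamma<\omega_1}$ is an antichain. Carry out the construction above with its name in $N$ and $p\in G_N$. Choose $q^*$ whose measure algebra contains $E_\delta$, and a probability $\lambda$ concentrated on $E_\delta$. Apply Lemma 7 with $\mathcal P$ saying that the listed set is one of the $E_\gamma$. By elementarity the copy is $E_\gamma$ for some $\gamma<\delta$. Then $\lambda'(E_\gamma\cap E_\delta)=1$, a contradiction. ∎

This completes the recursion.

## 6. Proof of the Theorem

Force with $\mathbb S_{\omega_2}*\mathbb B_{\omega_2}$. Cardinals are preserved by Lemma 4 and Corollary 8.

### Every Aronszajn tree is special

The forcings $\mathbb S_\alpha*\mathbb B_\alpha$, for $\alpha<\omega_2$, are complete subforcings with dense sets of size $\aleph_1$. Their union is dense, and the whole forcing is $\aleph_2$-cc. So every subset of $\omega_1$ appears at an intermediate stage.

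Using $2^{\aleph_1}=\aleph_2$, arrange that every name for a relation on $\omega_1\times\omega$ is considered at some later stage $\alpha$. Let $T_\alpha$ be that relation if it is then an Aronszajn tree with the prescribed levels, and a fixed special Aronszajn tree otherwise. By Lemma 4(b), the generic $x_\alpha$ specializes $T_\alpha$.

For any Aronszajn tree of the final model, the disjoint union of $\omega$ copies of it is isomorphic to a tree with the prescribed levels. That tree is Aronszajn in every intermediate model containing it. So it is some $T_\alpha$, and is special.

### The generic ladder system is a ♣-sequence

Let $(A_\delta)=\bigcup_{p\in G}\ell_p$. Suppose $(p,C)$ forces that $\dot X\subseteq\omega_1$ is uncountable. Carry out the construction of Section 5 with these objects in $N$ and $p\in G_N$.

In $W$, choose $q^*$ and a positive event $E\le C$ in its measure algebra that forces some ordinal $\ge\delta$ into $\dot X$. Let $\lambda_0\ll\mu_{q^*}$ be a probability concentrated on $E$. Fix $\delta_m\nearrow\delta$, and enumerate the triples $(\alpha,n,\varepsilon)$ with $\alpha\in N\cap\omega_2$, $n<\omega$ and rational $\varepsilon>0$.

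We construct probabilities $\lambda_0\gg\lambda_1\gg\cdots$. We maintain a finite list of tests, each with a strict upper bound on its value. At step $m$, take the $m$-th triple $(\alpha,n,\varepsilon)$ and add three tests.

**(T1)** The plain test at coordinate $0$ with functions $1_H-\lambda_m(H)$, where $H$ ranges over the countable algebra generated by the basic cylinders of $\Omega_{p_m}$. Its bound is $2^{-m}$.

**(T2)** The plain test at $\alpha$ with functions $1_H-L\mu_{p_n}^{x|\alpha}(H)$, where $H$ ranges over the corresponding algebra for $\Omega_{p_n}$. Its bound is $\varepsilon$. Its present value is
$$\int\big\|(\lambda_m^w|p_n-L\mu_{p_n}^w)^+\big\|\,d\lambda_m,$$
which by (O2) is less than $\varepsilon$ once $L$ is large.

**(T3)** A field test $(\alpha,\xi,0,\varphi)$ with bound $\varepsilon$, where $\xi=h_{p_{n'}}(\alpha)$ for some $n'\ge n$, and $\varphi$ is both $\delta$-simple and $\xi$-simple.

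To find (T3), first take $n'$ so large that $\|\chi_{\xi,\delta}\|_{\lambda_m,\xi}<\varepsilon/2$. This is possible because these norms tend to $0$ for a causal extension $\kappa\sim\mu_{q^*}$ of $\nu$, and $\lambda_m\ll\kappa$. Then choose $\varphi$ using (O3) and Lemma 1(b), splitting its terms as in Lemma 1(a).

Now apply Lemma 7, with error small enough to preserve all the strict bounds. List $E$ and all the sets $Z_j$ occurring in the fields $\varphi$. Let $\mathcal P$ require the following.

- The copy of $E$ is below $C$ and forces into $\dot X$ an ordinal above $\delta_m$ and above all ordinals chosen earlier.
- Each $\varphi'$ is $\xi$-simple, with the same colours and the same level-$\xi$ roots as $\varphi$, and with sets $Z_j'$.
- Each $\varphi'$ vanishes below level $\delta_m$ and on all levels used by the current $\psi$.

We obtain $\lambda_{m+1}$, an ordinal $\gamma_m<\delta$, and an event $E_m\in N$ with $\lambda_{m+1}(E_m)=1$. Some member of $G_N$ forces that $E_m\le C$ and that $E_m\Vdash\gamma_m\in\dot X$. In each field test, replace $\psi$ by $\psi+\varphi'$.

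By (T1), the marginals of the $\lambda_m$ on each $\Omega_{p_n}$ converge in total variation. Their limits define a probability $\lambda$ on $\Omega_q$, with $\lambda|p_n\ll\mu_{p_n}$ and $\lambda(E_m)=1$ for every $m$.

**Claim.** $\lambda$ is admissible.

For a field test, let $\psi_\infty$ be the sum of all the copies $\varphi'$ added to it. The bounds in (T2) pass to $\lambda$ as weak inequalities, and those in (T3) give $\|\chi_\xi-\psi_\infty\|_{\lambda,\xi}\le\varepsilon$.

To see this, note that in computing either supremum it suffices to consider choices with finitely many values that depend on some $x|p_k$. The levels of the copies tend to $\delta$, so only finitely many copies contribute to such a choice. The integrand is then a bounded function on a single $\Omega_{p_{k'}}$, where we have convergence in total variation.

By (T2), the part of $\lambda^w|p_n$ singular to $\mu_{p_n}^w$ has average mass at most $\varepsilon$, for every $\varepsilon$. So it vanishes.

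For a field test, all copies of a given $Z_j$ agree $\lambda$-almost everywhere. Hence
$$\psi_\infty=\sum_j1[k=k_j]\,1[s\in B_j(w)]\,1_{Z_j^\infty},$$
where the sum is finite and $B_j(w)$ lies above a fixed node of level $\xi$. Replace each $B_j(w)$ by its set of minimal elements. This gives a $\xi$-simple field $\hat\psi$.

Suppose the chain below $u$ meets $B_j(w)$ in $n_j$ nodes. Summing over the $j$ with $k_j=k$, we have
$$(\psi_\infty-\hat\psi)[u,k]=\sum_j(n_j-1)^+1_{Z_j^\infty}\le\Big(\sum_jn_j1_{Z_j^\infty}-1\Big)^+\le(\psi_\infty-\chi_\xi)[u,k].$$
Therefore $d_\lambda(\xi,\delta)\le2\varepsilon$. By (1) and Lemma 1(a), $d_\lambda(h_{p_n}(\alpha),\delta)\le2\varepsilon$. As $\varepsilon$ was arbitrary, the claim follows.

The measure $\lambda$ and the sequences $(\gamma_m)$ and $(E_m)$ lie in $V$, since $\mathbb S_{\omega_2}$ is σ-closed. Return to $V$. Extend $\bigcup_n\ell_{p_n}$ by assigning the ladder $\{\gamma_m:m<\omega\}$ to $\delta$.

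Lemma 3(b) gives a lower bound $\bar q$ of $G_N$ with this ladder sequence and with $\lambda\ll\mu_{\bar q}$. The event $\bigcap_mE_m$ has positive $\mu_{\bar q}$-measure. So $(\bar q,\bigcap_mE_m)$ is a condition below $(p,C)$, and it forces $A_\delta\subseteq\dot X$. Hence ♣ holds.

### Cardinal arithmetic

Every real of the extension is a ground model Borel function of a random point of some $\Omega_p$. It is therefore dominated by a ground model real, so $\mathfrak d=\aleph_1$. Counting names gives $2^{\aleph_0}\le\aleph_2$. Finally, CH fails, since CH together with ♣ would give a Suslin tree. ∎
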